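\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[text={160mm,240mm},centering]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\jet}{\operatorname{jet}}
\newcommand{\Sp}{\operatorname{Sp}}
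\newcommand{\Spa}{\operatorname{Sp}_{\mathrm{alg}}}

\title[Hypersurfaces containing a subvariety]{On the hyperbolicity of general hypersurfaces containing a given subvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kobayashi conjecture for linear systems with base points: a general hypersurface of large degree containing a given subscheme $Z$ is Kobayashi hyperbolic modulo $Z$. It follows that every hyperbolic projective variety lies in a smooth hyperbolic hypersurface, and that the absence of rational curves is neither open nor constructible in smooth projective families. We also show that Noguchi's hyperbolic embedding condition can fail for every compactification of a family of hyperbolic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A complex projective variety $X$ is \emph{Kobayashi hyperbolic modulo} a closed subset $Z$ if its Kobayashi pseudodistance separates any two distinct points which are not both in $Z$. Every entire curve of $X$ is then contained in $Z$. Write $\Sp(X)$ for the Zariski closure of the union of the entire curves of $X$. Write $\Spa(X)\subset\Sp(X)$ for the Zariski closure of the union of the images of the non-constant rational maps from abelian varieties. Lang conjectured that these two sets coincide, and that if $X$ is of general type, they form a proper subset modulo which $X$ is Kobayashi hyperbolic \cite{Lan86,Lan91}.

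For a general hypersurface of large degree both sets are empty, as predicted by Kobayashi and proved in \cite{Siu15,Bro17}. This gives no information on the hypersurfaces containing a given subvariety $Z$. They form a proper linear subsystem, and if $Z$ is a line, for instance, none of them is hyperbolic. One can ask whether Kobayashi's conjecture extends to such systems in the way Bertini's theorem does, that is, whether the general member fails to be hyperbolic only along the base locus. Our main result says that it does.

\begin{thmx}\label{thm:A}
Let $Y$ be a smooth projective variety of dimension $n\geqslant2$, with a very ample line bundle $L$. Let $\fa\subset\OO_Y$ be a non-zero ideal sheaf with zero set $Z$, and let $e\geqslant0$ be such that $\fa\otimes L^e$ is globally generated. If
\[
d\geqslant d_0(n,e):=2n^{2n+1}(e+2n^3),
\]
then a general hypersurface $H\in|\fa\otimes L^d|$ is Kobayashi hyperbolic modulo $Z$. In particular, every entire curve of $H$ lies in $Z$.
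\end{thmx}

Here \emph{general} refers to a non-empty Zariski open set, and nothing is assumed on the singularities of $Z$. The proof gives a lower bound for the Kobayashi metric near $Z$ (Proposition~\ref{prop:schwarz}). It also shows that a smooth general intersection of at least $n/2$ such hypersurfaces has ample cotangent bundle modulo $Z$ (Corollary~\ref{cor:cotangent}). For $Z=\varnothing$ this is Debarre's conjecture, proved in \cite{Xie18,BDa18}.

If $\Spa(Z)=Z$, for example if $Z$ is a union of positive-dimensional uniruled or abelian varieties, then Theorem~\ref{thm:A} gives $\Spa(H)=\Sp(H)=Z$. Thus Lang's conjecture holds in full for these non-hyperbolic hypersurfaces. For arbitrary $Z$ we obtain the following.

\begin{corx}\label{cor:B}
Every complex projective scheme $Z$ is a closed subscheme of a smooth hypersurface of some projective space which is Kobayashi hyperbolic modulo $Z$. This hypersurface is hyperbolic if $Z$ is. Moreover, each of the following statements holds for all projective varieties as soon as it holds for all smooth hypersurfaces of projective spaces.
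\begin{enumerate}
\item One has $\Sp(X)=\Spa(X)$.
\item A hyperbolic variety over a number field has finitely many rational points.
\item Hyperbolicity is Zariski open in projective families.
\end{enumerate}
\end{corx}

The question of Zariski openness was raised by Lang \cite[p.~176]{Lan86}. For the algebraic counterparts of hyperbolicity, including the absence of rational curves, the locus where they fail is known to be a countable union of closed subsets; see \cite{BJK}. We do not decide statement (3), but we show that for rational curves infinitely many closed subsets are needed, even when all fibers are smooth.

\begin{corx}\label{cor:C}
For every sufficiently large $d$, there is a smooth hypersurface of degree $d$ in $\PP^7$ which contains no rational curve and is a limit of smooth hypersurfaces containing rational curves. The smooth hypersurfaces of degree $d$ in $\PP^7$ containing a rational curve form a non-constructible set, on which the least degree of a rational curve is unbounded.
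\end{corx}

For singular fibers this behavior is already exhibited by Kummer varieties, by a theorem of Pirola \cite{Pir89}. Theorem~\ref{thm:A} transfers it to smooth ones.

Our last result concerns degenerations. Lang's analogue of the Mordell conjecture for families of hyperbolic varieties \cite{Lan74} was proved by Noguchi \cite{Nog85,Nog92} for families which are hyperbolically embedded, along the boundary of the base, in some compactification. He showed that families of curves of genus at least two have such a compactification. This leaves the question of whether every family does, which would remove the hypothesis from his theorem (see \cite{XY23} for another conditional approach). The answer is negative.

\begin{thmx}\label{thm:D}
There is a smooth projective family $\cX\to R$ of hyperbolic surfaces over a smooth affine curve which is not hyperbolically embedded along the boundary in any compactification. The same is true after any finite base change.
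\end{thmx}

The proof of Theorem~\ref{thm:D} is short, and it only needs the previously known case $Z=\varnothing$ of Theorem~\ref{thm:A}.

\medskip

Let us compare Theorem~\ref{thm:A} with earlier work. When $Z$ is empty it is due to Siu \cite{Siu15} for $Y=\PP^n$, and to Brotbek \cite{Bro17} in general, with an effective bound by Deng \cite{Den20}. In that case much better bounds than ours are available. B\'erczi and Kirwan \cite{BK24} obtained a polynomial bound in $\PP^n$, and Guo, Hou and Xie \cite{GHX26} recently reached the sharp degree $2n-2$ for almost every hypersurface when $n$ is large. These results concern complete linear systems. One can apply \cite{Bro17} on a blow-up of $Y$ along $Z$, but only to high multiples of an ample class, and this yields hypersurfaces with high multiplicity along $Z$. For the two corollaries we need hypersurfaces which are smooth along $Z$.

Note also that hyperbolicity modulo $Z$ cannot be deduced from Brody's lemma, because discs with large derivative at a point outside $Z$ may have all their Brody limits inside $Z$. For subvarieties of abelian varieties, the passage from entire curves to the Kobayashi pseudodistance is a theorem of Yamanoi \cite{Yam19}.

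Our proof uses several known techniques. Deformed Fermat equations and their Wronskians come from \cite{BDa18,Bro17}, and our height estimate is a variant of the effective Nakamaye theorem of \cite{Den20}. The device of turning positivity outside an unavoidable base locus into ampleness on a modification, which is an open condition, is that of \cite{Bro17} and of Brotbek and Deng \cite{BDe18}. The curvature computation is of the kind found in \cite{CG76,Dem97}.

\medskip

Here is an outline. Put $k=n-1$. The $k$-jet of an immersed curve in $Y\setminus Z$ defines a quotient of length $k+1$ of the sheaf $\fa$. We compactify the space of jets by taking limits of these quotients \emph{of $\fa$}, rather than of $\OO_Y$. This gives a projective variety $\Gamma\to Y$ with a tautological bundle $Q$. With this choice, sections of $\fa\otimes L^m$ generate the corresponding twist of $Q$ everywhere, including above $Z$, where they all vanish as sections of $L^m$. A section $s$ of $\fa\otimes L^d$ cuts out a closed subset $\Gamma_s\subset\Gamma$, and we prove that $\det Q\otimes L^{-1}$ is ample on the whole of $\Gamma_s$. By openness one example suffices, and we take
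\[
s=\sum_{|I|=\delta}a_I\,\tau^{(r+k)I},\qquad a_I\in H^0(Y,\fa\otimes L^{\varepsilon}).
\]
The vanishing of the $k$-jet of $s$ is a system of $k+1$ equations of degree $\delta$ in $[\tau_0^r:\dots:\tau_n^r]$. Along a curve in $\Gamma_s$, a resultant bounds the degree of this solution in terms of the degree of $Q$, and for large $r$ this is the required positivity. Finally, the Ahlfors--Schwarz lemma turns it into an estimate for holomorphic discs which degenerates only along $Z$.

\medskip

Section~\ref{sec:jets} constructs $\Gamma$. Section~\ref{sec:main} proves the positivity statement, and Section~\ref{sec:hyp} deduces Theorem~\ref{thm:A}. Corollaries~\ref{cor:B} and~\ref{cor:C} and Theorem~\ref{thm:D} are proved in Section~\ref{sec:families}.

\section{The geometry of jets along a base locus}\label{sec:jets}

\subsection{Conventions}
We work over $\C$. An entire curve is a non-constant holomorphic map defined on $\C$, and $\D$ is the unit disc. By Brody's theorem, a compact complex space is Kobayashi hyperbolic if and only if it has no entire curve; we then call it hyperbolic. We refer to \cite{Kob98} for these notions. Projective bundles parametrize rank one quotients.

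Until the end of Section~\ref{sec:hyp}, the data $Y,n,L,\fa,Z,e$ are those of Theorem~\ref{thm:A}, and $k$ is an integer with $1\leqslant k\leqslant n-1$. We set
\[
V_m:=H^0(Y,\fa\otimes L^m).
\]
The pull-back of $L$ to a variety mapping to $Y$ is still denoted by $L$.

\subsection{Principal parts}
Let $Y^{(k)}\subset Y\times Y$ be the subscheme defined by the $(k+1)$-st power of the ideal of the diagonal. Its projections $p_1,p_2$ to $Y$ are finite. For a coherent sheaf $\cF$ on $Y$, put $\cP(\cF):=p_{1*}p_2^*\cF$. This is a coherent $\OO_Y$-module, whose fiber at $y$ is $\cF/\fm_y^{k+1}\cF$. It is also a module over the locally free $\OO_Y$-algebra $\cP:=\cP(\OO_Y)$. If $N$ is a line bundle, then $\cP(N)$ is an invertible $\cP$-module and
\[
\cP(\cF\otimes N)=\cP(\cF)\otimes_{\cP}\cP(N).
\]
A section $s$ of $\cF$ gives a section $\jet(s):=p_2^*s$ of $\cP(\cF)$, and this is compatible with products. For a local function $g$ we have
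\begin{equation}\label{eq:nilpotent}
\jet(g)=g\cdot1+\nu\quad\text{in }\cP,\qquad\text{with }\nu^{k+1}=0.
\end{equation}

\subsection{A compactification of the space of jets}
Let $\mathrm{Gr}\to Y$ be the Grassmannian of locally free quotients of rank $k+1$ of the coherent sheaf $\cP(\fa)$. It is a projective scheme. Let $\gamma:(\C,0)\to(Y,y)$ be a holomorphic germ with $y\notin Z$ and $\gamma'(0)\neq0$. Composition with $\gamma$ is a surjection
\[
\fa/\fm_y^{k+1}\fa=\OO_{Y,y}/\fm_y^{k+1}\longrightarrow\C[t]/(t^{k+1}),
\]
and so it defines a point $[\gamma]\in\mathrm{Gr}$. Let $\Gamma$ be the Zariski closure of these points, with its reduced structure. Let $\pi:\Gamma\to Y$ be the projection and $\pi^*\cP(\fa)\to Q$ the tautological quotient, and put
\[
\cW:=\det Q.
\]
For $\fa=\OO_Y$ this is the familiar compactification by curvilinear subschemes. The point $[\gamma]$ depends algebraically on the $k$-jet of $\gamma$, so
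\begin{equation}\label{eq:dim}
\dim\Gamma\leqslant n(k+1)\leqslant n^2.
\end{equation}

The kernel $\mathscr K$ of $\pi^*\cP(\fa)\to Q$ is a $\pi^*\cP$-submodule. Indeed, multiplication induces a map $\pi^*\cP\otimes\mathscr K\to Q$ which vanishes at every point $[\gamma]$. These points are dense in the reduced scheme $\Gamma$ and $Q$ is locally free, so the map is zero. Hence $Q$ is a $\pi^*\cP$-module, and we can define
\[
Q_m:=Q\otimes_{\pi^*\cP}\pi^*\cP(L^m).
\]
This is a locally free quotient of rank $k+1$ of $\pi^*\cP(\fa\otimes L^m)$. For $s\in V_m$ we denote by $j(s)\in H^0(\Gamma,Q_m)$ the image of $\jet(s)$. Its value at $[\gamma]$ is $s\circ\gamma$ modulo $t^{k+1}$.

\begin{lem}\label{lem:Q}
One has $\det Q_m\cong\cW\otimes L^{(k+1)m}$. If $m\geqslant e+k$, then the sections $j(s)$, for $s\in V_m$, generate $Q_m$ at every point of $\Gamma$, and $\det Q_m\otimes L$ is ample.
\end{lem}

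\begin{proof}
A local frame of $L^m$ identifies $Q_m$ with $Q$. If the frame is multiplied by a unit $g$, this identification changes by the action of $\jet(g)$. By \eqref{eq:nilpotent}, that action has determinant $g^{k+1}$. This proves the first assertion.

The space $V_e$ generates the stalk of $\fa\otimes L^e$ at any $y\in Y$. If $m-e\geqslant k$, then $H^0(Y,L^{m-e})$ surjects onto $L^{m-e}/\fm_y^{k+1}L^{m-e}$, because $L$ is very ample. Taking sums of products, we see that $V_m$ surjects onto the fiber of $\cP(\fa\otimes L^m)$ at $y$. So $V_m$ generates $Q_m$, and the induced morphism from $\Gamma$ to the product of $Y$ and the Grassmannian of quotients of $V_m$ is injective. This morphism is thus finite, and $\det Q_m\otimes L$ is the pull-back of an ample line bundle.
\end{proof}

\subsection{An open condition}
For $\bs=(s_1,\dots,s_c)\in V_d^{\oplus c}$, let $\Gamma_{\bs}\subset\Gamma$ be the reduced common zero set of $j(s_1),\dots,j(s_c)$. We shall consider the condition
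\begin{equation}\label{eq:star}\tag{$\ast$}
\cW\otimes L^{-1}\ \text{ is ample on }\ \Gamma_{\bs}.
\end{equation}

\begin{lem}\label{lem:open}
The set of $\bs\in V_d^{\oplus c}$ satisfying \eqref{eq:star} is Zariski open.
\end{lem}

\begin{proof}
The sets $\Gamma_{\bs}$ are the reduced fibers of a closed subscheme of $V_d^{\oplus c}\times\Gamma$, which is proper over $V_d^{\oplus c}$. Ampleness on the fibers of a proper morphism is an open condition on the base, with no flatness assumption \cite[Theorem 1.2.17]{Laz04}.
\end{proof}

\section{Positivity on the space of jets}\label{sec:main}

\subsection{The main technical result}
This section is devoted to the following statement.

\begin{thm}\label{thm:tech}
Assume that $n\leqslant c(k+1)\leqslant2n-1$ and that $d\geqslant d_0(n,e)$. Then a general $\bs\in V_d^{\oplus c}$ satisfies \eqref{eq:star}.
\end{thm}

By Lemma~\ref{lem:open}, it is enough to construct one such $\bs$.

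\subsection{Setting}
Put $\delta:=n^2$, and write
\[
d=\varepsilon+(r+k)\delta\qquad\text{with }e+k\leqslant\varepsilon<e+k+\delta.
\]
Let $B:=e+2n^3$, so that $d_0(n,e)=2n\delta^nB$. Since $\varepsilon+k\delta+1\leqslant e+k+(k+1)\delta\leqslant B$, we have $r\delta\geqslant2n\delta^nB-B\geqslant(2n-1)\delta^nB$. Therefore
\begin{equation}\label{eq:r}
r\geqslant c(k+1)\,\delta^{n-1}(\varepsilon+k\delta+1).
\end{equation}

Fix sections $\tau_0,\dots,\tau_n\in H^0(Y,L)$ with no common zero. Let $\A$ be the vector space of families $\ba=(a_{i,I})$ of elements of $V_\varepsilon$, indexed by $1\leqslant i\leqslant c$ and by the multi-indices $I\in\mathbb N^{n+1}$ with $|I|=\delta$. To $\ba\in\A$ we attach $\bs(\ba)\in V_d^{\oplus c}$, given by
\[
s_i(\ba):=\sum_{|I|=\delta}a_{i,I}\,\tau^{(r+k)I}.
\]

By \eqref{eq:nilpotent} and the binomial formula, $\jet(\tau_l^{r+k})$ is divisible by $\tau_l^r$ in the locally free $\OO_Y$-module $\cP(L^{r+k})$. We can thus write
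\[
\jet(\tau_l^{r+k})=\tau_l^r\,\theta_l,\qquad\theta_l\in H^0\big(Y,\cP(L^{r+k})\otimes_{\OO_Y}L^{-r}\big).
\]
Where $\tau_l\neq0$, the section $\theta_l$ generates this invertible $\cP$-module. Put $E:=Q_d\otimes_{\OO_\Gamma}L^{-r\delta}$. For $a\in V_\varepsilon$ and $|I|=\delta$, the module structure of $Q$ gives a section
\[
\alpha_I(a):=\theta^I\cdot j(a)\in H^0(\Gamma,E).
\]
By construction and by Lemma~\ref{lem:Q},
\begin{equation}\label{eq:relation}
j\big(s_i(\ba)\big)=\sum_{|I|=\delta}\tau^{rI}\alpha_I(a_{i,I}),
\qquad
\det E\cong\cW\otimes L^{(k+1)(\varepsilon+k\delta)}.
\end{equation}

For a non-empty subset $J\subset\{0,\dots,n\}$, let $\Gamma^J\subset\Gamma$ be the locally closed set on which $\tau_l\neq0$ exactly for $l\in J$. These sets partition $\Gamma$. Let $\PP_J$ be the projective space with coordinates $(x_l)_{l\in J}$. Let $\mathbb I_J$ be the set of multi-indices of weight $\delta$ supported in $J$.

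\begin{lem}\label{lem:surj}
If $w\in\Gamma^J$ and $I\in\mathbb I_J$, the linear map $V_\varepsilon\to E_w$, $a\mapsto\alpha_I(a)(w)$, is surjective.
\end{lem}

\begin{proof}
Since $\varepsilon\geqslant e+k$, the map $V_\varepsilon\to(Q_\varepsilon)_w$ is surjective by Lemma~\ref{lem:Q}. Multiplication by $\theta^I$ is an isomorphism from $Q_\varepsilon$ to $E$ near $w$.
\end{proof}

Note that this holds whether or not $w$ lies above $Z$.

\subsection{Finiteness of the set of solutions}
For $\ba\in\A$ and $w\in\Gamma^J$, consider the set
\[
\Sigma(\ba,w):=\Big\{[x]\in\PP_J\ \Big|\ \sum_{I\in\mathbb I_J}\alpha_I(a_{i,I})(w)\,x^I=0\ \text{ in }E_w\ \text{ for }1\leqslant i\leqslant c\Big\}.
\]
Once a basis of $E_w$ is chosen, it is defined by $c(k+1)\geqslant n$ forms of degree $\delta$.

\begin{lem}\label{lem:finite}
For general $\ba\in\A$, the set $\Sigma(\ba,w)$ is finite for every $w\in\Gamma$.
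\end{lem}

\begin{proof}
We first recall a standard count (compare \cite{Ben11}): among all $q$-tuples $(P_1,\dots,P_q)$ of forms of degree $\delta$ on $\PP^q$, those with infinitely many common zeros have codimension at least $\delta+1$. Indeed, for such a tuple there is an $i\leqslant q$ such that the zero set of $P_1,\dots,P_{i-1}$ has pure dimension $q-i+1\geqslant1$, and $P_i$ vanishes on one of its components. Any $\delta+1$ distinct points impose independent conditions on forms of degree $\delta$. So for fixed $P_1,\dots,P_{i-1}$, the form $P_i$ lies in a finite union of linear subspaces of codimension at least $\delta+1$.

Now fix $J$, and let $q=\dim\PP_J\leqslant n$. If $q=0$ there is nothing to prove. Otherwise, consider the closed subset of $\A\times\Gamma^J$ where $\Sigma(\ba,w)$ is infinite. For fixed $w$, Lemma~\ref{lem:surj} shows that the linear map sending $\ba$ to the $c(k+1)$ forms defining $\Sigma(\ba,w)$ is surjective. Applying the count to the first $q$ of them, we see that the fiber of our closed subset above $w$ has codimension at least $\delta+1$ in $\A$. By \eqref{eq:dim}, $\dim\Gamma^J\leqslant\delta$, so this subset does not dominate $\A$.
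\end{proof}

\subsection{A height estimate}

\begin{lem}\label{lem:height}
Let $q\geqslant1$ and $S=H^0(\PP^q,\OO(\delta))$. Let $C$ be a smooth projective curve, $\cE$ a vector bundle on $C$ which is generically generated by its global sections, and $\alpha:\cE^\vee\to S\otimes\OO_C$ a morphism. Assume that for general $p\in C$, the forms in $\alpha(\cE_p^\vee)$ have finitely many common zeros. Let $x:C\to\PP^q$ be a morphism such that $x(p)$ is one of these zeros for general $p$. Then
\[
\deg x^*\OO(1)\leqslant\delta^{q-1}\deg\cE.
\]
\end{lem}

\begin{proof}
Let $\cS\subset S\otimes\OO_C$ be the image of $\alpha$. Then $\cS^\vee$ is a subbundle of $\cE$. The quotient is generically generated by global sections, so it has non-negative degree. Hence $-\deg\cS\leqslant\deg\cE$.

Fix a general point $p$. The subspace $\cS_p\subset S$ has finitely many common zeros, so it has dimension at least $q$, and a general $q$-dimensional subspace $\Lambda\subset\cS_p$ still has finitely many common zeros. Choose a subspace $S'\subset S$ with $S'\cap\cS_p=\Lambda$ and $S'+\cS_p=S$. The kernel $\cS'$ of $\cS\to(S/S')\otimes\OO_C$ has rank $q$, and its fiber at $p$ is $\Lambda$. As $\cS/\cS'$ is a subsheaf of a trivial bundle,
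\[
-\deg\cS'\leqslant-\deg\cS\leqslant\deg\cE.
\]

Let $\operatorname{Res}(P_1,\dots,P_q,u)$ be the resultant of $q$ forms of degree $\delta$ and one linear form $u$. It is an irreducible polynomial which vanishes exactly when these forms have a common zero. It has degree $\delta^{q-1}$ in each $P_i$ and degree $\delta^q$ in $u$ \cite[Chapter 13]{GKZ94}. Its zero set is invariant under the action of $\mathrm{GL}_q$ on $(P_1,\dots,P_q)$. So it is multiplied by a character under this action, and by homogeneity the character is $\det^{\delta^{q-1}}$. Evaluating on local frames of $\cS'$, we obtain a section
\[
\mathbf R\in H^0\big(C,(\det\cS')^{-\delta^{q-1}}\big)\otimes\C[u]_{\delta^q},
\]
which is non-zero at $p$.

At each point $p'\in C$, the polynomial $\mathbf R(p')$ vanishes on the hyperplane $\{u\mid u(x(p'))=0\}$, so it is divisible by the equation of that hyperplane. Multiplication by this equation makes $x^*\OO(-1)\otimes\C[u]_{\delta^q-1}$ a subbundle of $\OO_C\otimes\C[u]_{\delta^q}$. It follows that $(\det\cS')^{-\delta^{q-1}}\otimes x^*\OO(-1)$ has a non-zero section. Its degree is therefore non-negative, which gives the result.
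\end{proof}

\subsection{Proof of Theorem \ref{thm:tech}}
Take $\ba$ as in Lemma~\ref{lem:finite}, and put $\bs=\bs(\ba)$. We claim that $\cW\otimes L^{-2}$ is nef on $\Gamma_{\bs}$.

Let $C\to\Gamma_{\bs}$ be a morphism from a smooth connected projective curve. Let $J$ be the set of $l$ such that $\tau_l$ is not identically zero on $C$, so that the general point of $C$ maps to $\Gamma^J$. The sections $\tau_l^r$, for $l\in J$, have no common zero on $C$. They define a morphism $x:C\to\PP_J$ with $\deg x^*\OO(1)=r\deg_CL$.

By Lemma~\ref{lem:surj}, the bundle $\cE:=E^{\oplus c}|_C$ is generically generated by its global sections. The sections $(\alpha_I(a_{i,I}))_{1\leqslant i\leqslant c}$ of $\cE$, for $I\in\mathbb I_J$, define a morphism $\cE^\vee\to H^0(\PP_J,\OO(\delta))\otimes\OO_C$. At a general point of $C$, the forms in its image have finitely many common zeros by Lemma~\ref{lem:finite}. They vanish at $x$ by \eqref{eq:relation}, because $\tau^{rI}$ is zero on $C$ for $I\notin\mathbb I_J$. Lemma~\ref{lem:height} gives
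\[
r\deg_CL\leqslant c\,\delta^{n-1}\deg_CE.
\]
This also holds if $\PP_J$ is a point, since then $\deg_CL=0$ and $\deg_CE\geqslant0$. Together with \eqref{eq:r} and \eqref{eq:relation}, it yields
\[
\deg_C\cW=\deg_CE-(k+1)(\varepsilon+k\delta)\deg_CL\geqslant(k+1)\deg_CL\geqslant2\deg_CL,
\]
which proves the claim.

By Lemma~\ref{lem:Q}, $\cW\otimes L^b$ is ample on $\Gamma$ for some $b>0$. Hence
\[
(\cW\otimes L^{-1})^{b+2}=(\cW\otimes L^{-2})^{b+1}\otimes(\cW\otimes L^b)
\]
is ample on $\Gamma_{\bs}$. So $\bs$ satisfies \eqref{eq:star}, and we conclude by Lemma~\ref{lem:open}.\qed

\section{From positivity to hyperbolicity}\label{sec:hyp}

\subsection{An estimate for holomorphic discs}
Fix a smooth hermitian metric on $L$ with positive curvature, and measure tangent vectors of $Y$ with its curvature form. Put $\chi:=\big(\sum|g|^2\big)^{1/2}$, where $g$ runs over a basis of $V_e$. This is a continuous function on $Y$ whose zero set is $Z$.

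\begin{prop}\label{prop:schwarz}
Let $s\in V_d$ satisfy \eqref{eq:star}, and let $H\subset Y$ be its zero set. There is a constant $K$ such that every holomorphic map $f:\D\to H$ satisfies
\[
\chi(f(z))^3\,|f'(z)|\leqslant\frac{K}{1-|z|^2}\qquad\text{for all }z\in\D.
\]
\end{prop}

\begin{proof}
Composing with an automorphism of $\D$, we may assume that $z=0$. We may also assume that $f$ is not constant and that $f(\D)\not\subset Z$. Then
\[
\D^\circ:=\{z\in\D\mid f(z)\notin Z,\ f'(z)\neq0\}
\]
has discrete complement in $\D$. We write $\partial\bar\partial$ for $\partial^2/\partial z\partial\bar z$. The constants implied by $\lesssim$ and $\gtrsim$ below are positive and independent of $f$.

\smallskip
\emph{Step 1: associated curves.}
Choose a holomorphic frame of $f^*L$, of squared norm $\exp(-\varphi)$. Then $\lambda:=\partial\bar\partial\varphi=|f'|^2$. Put $m=e+k$, and let $g_1,\dots,g_N$ be a basis of $V_m$. In our frame, the $g_i\circ f$ form a holomorphic map $G:\D\to\C^N$. For $0\leqslant l\leqslant k$, set
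\[
G_l:=G\wedge G'\wedge\dots\wedge G^{(l)},\qquad
h_l:=|G_l|^2\exp\big(-(l+1)m\varphi\big),\qquad
\mu_l:=\frac{l(l+1)}2.
\]
We have
\begin{equation}\label{eq:lower}
h_l\gtrsim(\chi\circ f)^{2(l+1)}\lambda^{\mu_l}.
\end{equation}
To see this, take $g\in V_e$ and $\ell_0,\ell_1\in H^0(Y,L)$. Along $f$, the Wronskian of the $l+1$ sections $g\,\ell_0^{k-i}\ell_1^i\in V_m$, $0\leqslant i\leqslant l$, is a fixed linear combination of the coordinates of $G_l$. Where $\ell_0\neq0$, it equals
\[
\Big(\prod_{i=0}^l i!\Big)\,\big((g\ell_0^k)\circ f\big)^{l+1}\Big(\big((\ell_1/\ell_0)\circ f\big)'\Big)^{\mu_l}.
\]
Since $L$ is very ample and the unit tangent bundle of $Y$ is compact, there are finitely many pairs $(\ell_0,\ell_1)$ such that, at each unit tangent vector $v$, both $|\ell_0|$ and $|d(\ell_1/\ell_0)(v)|$ exceed a fixed positive constant for one of these pairs. Letting $g$ run over a basis of $V_e$, we obtain \eqref{eq:lower}.

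In particular, all the $h_l$ are positive on $\D^\circ$. On $\D\setminus\D^\circ$ the vectors $G$ and $G'$ are linearly dependent, so $h_k$ vanishes there.

For $0\leqslant l<k$, put $\Omega_l:=\partial\bar\partial\log|G_l|^2$ on $\D^\circ$, and let $\Omega:=\sum_{l<k}\Omega_l$. The Pl\"ucker formula $\Omega_l=|G_{l-1}|^2|G_{l+1}|^2/|G_l|^4$, in which $G_{-1}=1$ (see \cite{CG76}), reads $\Omega_l=h_{l-1}h_{l+1}/h_l^2$ with $h_{-1}=1$. As $h_0\lesssim1$, we get by induction
\begin{equation}\label{eq:upper}
h_l=h_0^{l+1}\prod_{i<l}\Omega_i^{l-i}\lesssim\Omega^{\mu_l}\qquad(0\leqslant l\leqslant k).
\end{equation}

\smallskip
\emph{Step 2: the use of \eqref{eq:star}.}
Choose $M>0$ and sections $\sigma_1,\dots,\sigma_b$ generating $(\cW\otimes L^{-1})^M$ on $\Gamma_s$. By Lemma~\ref{lem:Q}, the sections $\omega_\beta=j(g_{\beta_0})\wedge\dots\wedge j(g_{\beta_k})$, for $\beta_0<\dots<\beta_k$, generate $\det Q_m=\cW\otimes L^{(k+1)m}$. Give $\cW$ any continuous metric, and put
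\[
\psi:=\frac1M\log\sum_i|\sigma_i|^2-\log\sum_\beta|\omega_\beta|^2.
\]
This function does not depend on the metric on $\cW$. It is continuous on the compact space $\Gamma_s$, hence bounded.

The formula $\hat f(z):=[t\mapsto f(z+t)]$ defines a holomorphic map $\hat f:\D^\circ\to\Gamma_s$. The derivatives of order at most $k$, taken in our frame, trivialize $\hat f^*Q_m$, and in this trivialization the $\omega_\beta$ are the coordinates of $G_k$. Let $\tilde\sigma_i$ be the holomorphic functions representing the $\hat f^*\sigma_i$ in the induced frame. Then
\[
\log h_k+\psi\circ\hat f=\frac1M\log\sum_i|\tilde\sigma_i|^2+\varphi.
\]
So this function is smooth on $\D^\circ$, and
\begin{equation}\label{eq:curv}
\partial\bar\partial\big(\log h_k+\psi\circ\hat f\big)\geqslant\lambda.
\end{equation}

\smallskip
\emph{Step 3: the Ahlfors--Schwarz lemma.}
Put $\eta:=1/(m\mu_k)$ and $\mu:=\mu_k+\eta\sum_{l<k}\mu_l$. Define a positive function $\rho$ on $\D^\circ$ by
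\[
\rho^{\mu}:=\exp(\psi\circ\hat f)\;h_k\prod_{l<k}h_l^{\eta}.
\]
Since $\psi$ is bounded and $h_k$ vanishes outside $\D^\circ$, the extension of $\rho$ by zero is continuous on $\D$. By \eqref{eq:upper}, $\rho\lesssim\Omega$. By \eqref{eq:curv} and the identity $\sum_{l<k}(l+1)=\mu_k$,
\[
\mu\,\partial\bar\partial\log\rho\geqslant\lambda+\eta\sum_{l<k}\big(\Omega_l-(l+1)m\lambda\big)=\eta\,\Omega.
\]
Thus $\partial\bar\partial\log\rho\geqslant\kappa\rho$ wherever $\rho>0$, for some $\kappa>0$ independent of $f$. The Ahlfors--Schwarz lemma gives $\rho(0)\leqslant2/\kappa$.

On the other hand, \eqref{eq:lower} gives $\rho^\mu\gtrsim(\chi\circ f)^{2\mu'}\lambda^\mu$, where
\[
\mu'=k+1+\eta\mu_k\leqslant k+2\leqslant3\mu.
\]
As $\chi$ is bounded, $(\chi\circ f)^6\lambda\lesssim\rho$. Evaluating at $0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorem~\ref{thm:tech} with $c=1$ and $k=n-1$. A general $H$ then satisfies the estimate of Proposition~\ref{prop:schwarz}. Let $d_\chi$ be the pseudodistance on $Y$ obtained by integrating the length function $v\mapsto\chi^3|v|$. Applying the estimate to each disc of a chain, we see that the Kobayashi pseudodistance of $H$ is at least a positive constant times $d_\chi$. If $y\notin Z$, then $\chi$ is bounded below by a positive constant near $y$. Hence $d_\chi(y,y')>0$ for all $y'\neq y$.
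\end{proof}

\subsection{Complete intersections}
The case $k=1$ of Theorem~\ref{thm:tech} gives the analogous statement for cotangent bundles.

\begin{cor}\label{cor:cotangent}
Let $n/2\leqslant c\leqslant n-1$ and $d\geqslant d_0(n,e)$. Let $X$ be the intersection of $c$ general members of $|\fa\otimes L^d|$, and assume that $X$ is smooth of dimension $n-c$. Then the augmented base locus of $\OO_{\PP(\Omega_X)}(1)$ lies above $Z$.
\end{cor}

\begin{proof}
Take $k=1$ and $m=e+1$. By Theorem~\ref{thm:tech}, the equations $\bs$ of $X$ satisfy \eqref{eq:star}. Let $P=\PP(\Omega_X)$, and let $P^\circ$ be its part above $X\setminus Z$. Sending a tangent direction to the corresponding $1$-jet defines a morphism $\iota:P^\circ\to\Gamma_{\bs}$ with $\iota^*\cW=\OO_P(1)|_{P^\circ}$. For $g_1,g_2\in V_m$, the section $\iota^*(j(g_1)\wedge j(g_2))$ is $g_1dg_2-g_2dg_1$, which is regular on all of $P$.

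Let $\sigma$ be a section of $(\cW\otimes L^{-1})^M$ on $\Gamma_{\bs}$. The sections $\omega_\beta$ considered above generate $\det Q_m$, so $|\sigma|^2\lesssim(\sum|\omega_\beta|^2)^M$ by compactness. Hence $\iota^*\sigma$ is bounded for a continuous metric on $\OO_P(M)\otimes L^{-M}$, and it extends to $P$ by Riemann's theorem. By \eqref{eq:star}, the stable base locus of $\OO_P(1)\otimes L^{-1}$ is therefore disjoint from $P^\circ$. For large $b$ the bundle $\OO_P(1)\otimes L^b$ is ample, and the result follows from $\OO_P(b+1)=(\OO_P(1)\otimes L^{-1})^b\otimes(\OO_P(1)\otimes L^b)$.
\end{proof}

\section{Smooth hypersurfaces and families}\label{sec:families}

\subsection{Reduction to smooth hypersurfaces}
We need two elementary facts. The first is the Bertini theorem of Kleiman and Altman \cite{KA79}.

\begin{lem}\label{lem:bertini}
Let $Z\subset\PP^N$ be a closed subscheme with ideal $\fa$, and let $Z_i$ be the set of points where its tangent space has dimension $i$. Assume that $\dim Z_i+i<N$ whenever $Z_i\neq\varnothing$. If $\fa(d)$ is globally generated, then a general member of $|\fa(d)|$ is smooth.
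\end{lem}

\begin{proof}
Outside $Z$ this is Bertini's theorem. At $z\in Z_i$, the differentials of the sections of $\fa(d)$ span a space of dimension $N-i$. So being singular at $z$ imposes $N-i>\dim Z_i$ linear conditions.
\end{proof}

\begin{lem}\label{lem:lift}
Let $T$ be an affine variety, $\cZ\subset\PP^N\times T$ a closed subscheme, and $o\in T$. For large $d$, every form of degree $d$ vanishing on the scheme-theoretic fiber $\cZ_o$ is the value at $o$ of a regular family $(F_t)_{t\in T}$ of forms with $F_t|_{\cZ_t}=0$.
\end{lem}

\begin{proof}
The ideal sheaf of $\cZ$ surjects onto the ideal sheaf of $\cZ_o$ in $\PP^N\times\{o\}$. By Serre's vanishing theorem, the map on global sections is surjective after a large twist.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Embed $Z$ in a projective space, and embed the latter linearly in $\PP^N$, with $N$ so large that Lemma~\ref{lem:bertini} applies. By Theorem~\ref{thm:A}, a general hypersurface $H\supset Z$ of large degree is smooth and Kobayashi hyperbolic modulo $Z$. So $\Sp(H)=\Sp(Z)$, and $H$ is hyperbolic if $Z$ is.

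An entire curve passes through a general point of the image of any non-constant rational map from an abelian variety to $H$. Such an image thus lies in $Z$, and $\Spa(H)=\Spa(Z)$. This gives the reduction of statement (1).

If $Z$ is defined over a number field, then $H$ can be chosen over the same field, because the rational points of a projective space are Zariski dense. This gives the reduction of (2).

For (3), let $\cZ\to T$ be a projective family with a hyperbolic fiber $\cZ_o$. We may assume that $T$ is affine and that $\cZ\subset\PP^N\times T$, with $N$ large. By the above and Lemma~\ref{lem:lift}, on a Zariski neighborhood of $o$ there is a family of smooth hypersurfaces $H_t\supset\cZ_t$ with $H_o$ hyperbolic. If (3) holds for this family, then $H_t$, and hence $\cZ_t$, is hyperbolic on a Zariski neighborhood of $o$.
\end{proof}

\subsection{Rational curves in smooth families}
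We use the following theorem of Pirola \cite{Pir89}: \emph{if $A$ is a very general principally polarized abelian threefold, then the Kummer variety $A/\{\pm1\}$ contains no rational curve.}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $T$ be an irreducible affine open subset of the moduli space of principally polarized abelian threefolds with level $3$ structure. Let $\cZ\subset\PP^M\times T$ be the quotient of the universal family $(A_t)$ by $\{\pm1\}$. Choose $o\in T$ such that $\cZ_o=A_o/\{\pm1\}$ has no rational curve.

Period matrices with entries in $\mathbb Q(i)$ are dense in the Siegel space, and the corresponding threefolds are isogenous to $(\C/\mathbb Z[i])^3$. The image in $\cZ_t$ of an elliptic subgroup of $A_t$ is a rational curve. So the set $T'$ of those $t$ for which $\cZ_t$ contains a rational curve is dense in $T$ for the Euclidean topology.

The threefold $\cZ_o$ has finitely many singular points, each with a tangent space of dimension $6$. The union of its secant lines and embedded tangent spaces thus has dimension at most $7$, and a general linear projection embeds $\cZ_o$ in $\PP^7$. After shrinking $T$ around $o$, the same projection embeds $\cZ$ in $\PP^7\times T$. Lemma~\ref{lem:bertini} applies to $\cZ_o\subset\PP^7$, since $3+3<7$ and $0+6<7$.

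Let $d$ be large, and let $H_o$ be a general hypersurface of degree $d$ containing $\cZ_o$. It is smooth. By Theorem~\ref{thm:A}, any rational curve of $H_o$ would lie in $\cZ_o$, so there is none. By Lemma~\ref{lem:lift}, after shrinking $T$ again, $H_o$ belongs to a family of smooth hypersurfaces $H_t\supset\cZ_t$. These contain rational curves for $t\in T'$, which proves the first assertion.

Let $\mathscr R_a$ be the set of smooth hypersurfaces of degree $d$ containing a rational curve of degree at most $a$, and let $\mathscr R=\bigcup_a\mathscr R_a$. Each $\mathscr R_a$ is Zariski closed in the space of smooth hypersurfaces, because rational curves specialize to unions of rational curves. Its preimage in $T$ does not contain $o$. The preimage of $\mathscr R$ is therefore a countable union of proper closed subsets of $T$, and it is dense. Such a set is not constructible, since a dense constructible set contains a non-empty Zariski open set. Hence $\mathscr R$ is not constructible, and in particular $\mathscr R\neq\mathscr R_a$ for every $a$.
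\end{proof}

\subsection{Hyperbolic embedding along the boundary}
A subspace $U$ of a compact complex space is \emph{hyperbolically embedded} if any two distinct points of its closure have neighborhoods whose intersections with $U$ are at positive distance for the Kobayashi pseudodistance $d_U$. We use Kiernan's extension theorem \cite{Kie72} (see also \cite[\S6.3]{Kob98}): \emph{in this situation, every holomorphic map to $U$ from the complement of a normal crossing divisor in a complex manifold extends to a holomorphic map from the whole manifold to the ambient space.}

Let $\cX\to R$ be a proper family over a smooth affine curve with smooth completion $\overline R$. A \emph{compactification} is a compact complex space $\overline{\cX}\to\overline R$ which restricts to $\cX$ over $R$ and in which $\cX$ is dense. Following \cite{Nog85}, the family is \emph{hyperbolically embedded along the boundary} if each point of $\overline R\setminus R$ has a punctured neighborhood over which $\cX$ is hyperbolically embedded in $\overline{\cX}$.

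\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $d\geqslant d_0(3,0)$, let $F=x_0^d+x_1^d+x_2^d+x_3^d$, and let $G$ be a general form of degree $d$. Put $X_t:=(F+tG=0)\subset\PP^3$. By Theorem~\ref{thm:A} with $\fa=\OO_{\PP^3}$, the surface $X_t$ is smooth and hyperbolic for $t$ in a non-empty Zariski open subset $R\subset\A^1\setminus\{0\}$. Let $\cX\to R$ be the corresponding family.

Suppose that it is hyperbolically embedded along the boundary in $\overline{\cX}$. Let $X\to\Delta$ be the restriction of the pencil to a small disc around $0$. This is a smooth proper family, and $U:=X\setminus X_0$ is hyperbolically embedded in $\overline{\cX}$. By Kiernan's theorem, the inclusion of $U$ extends to a holomorphic map $\Phi:X\to\overline{\cX}|_\Delta$ over $\Delta$. It is proper, so $\Phi(X)$ is an irreducible analytic set of dimension $3$. Its subset $\Phi(X_0)$ is defined by the single equation $t=0$, and hence
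\begin{equation}\label{eq:dim2}
\dim\Phi(X_0)=2.
\end{equation}

We claim that $\Phi$ is constant on every line of $X_0$. Take two points $p,q$ on such a line, and an affine map $\ell:\C\to\C^4\setminus\{0\}$ with $F\circ\ell=0$, $[\ell(0)]=p$ and $[\ell(1)]=q$. The polynomials $(\partial F/\partial x_i)\circ\ell$ have no common zero, so there is a polynomial map $v:\C\to\C^4$ with $dF_{\ell(z)}(v(z))=1$. Fix $\varrho>1$. By the implicit function theorem, for $|z|\leqslant\varrho$ and small $t$, the equation
\[
(F+tG)\big(\ell(z)+y\,v(z)\big)=0
\]
has a holomorphic solution $y=y(z,t)$ with $y(z,0)=0$. This gives holomorphic maps $f_t:\{|z|<\varrho\}\to X_t$ with $f_t(0)\to p$ and $f_t(1)\to q$ as $t\to0$. For $t\neq0$, the distance $d_U(f_t(0),f_t(1))$ is at most the Poincar\'e distance between $0$ and $1/\varrho$ in $\D$. Letting $\varrho$ tend to infinity, we find sequences $p_i\to p$ and $q_i\to q$ of points of $U$ with $d_U(p_i,q_i)\to0$. Since $U$ is hyperbolically embedded, $\Phi(p)=\Phi(q)$, as claimed.

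If $\zeta^d=-1$, the section $D$ of $X_0$ by the plane $x_0=\zeta x_1$ is a union of $d$ concurrent lines. So $\Phi(D)$ is a single point $\xi$. A plane section of $X_0$ close to $D$ is mapped into a Stein neighborhood of $\xi$. It is compact and connected, and it meets $D$, so it is mapped to $\xi$. These plane sections cover a non-empty open subset of $X_0$. Hence $\Phi$ is constant on $X_0$, which contradicts \eqref{eq:dim2}.

After a finite base change, the pull-back of $X\to\Delta$ is still a smooth family with central fiber $X_0$, and the same argument applies.
\end{proof}

\end{document}
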